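\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hrw}{h_{\mathrm{RW}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the dimension and entropy of Furstenberg measure\\ without separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
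\maketitle

\begin{abstract}
Let $\mu$ be a probability measure on $SL_2(\R)$ with finite first moment, whose support generates an unbounded and totally irreducible group, and let $\nu$ be its stationary measure on the projective line. We prove that
\[
\dim\nu=\min\Bigl\{1,\frac{\hrw(\mu)}{2\chi(\mu)}\Bigr\}.
\]
No Diophantine condition is imposed, and $\mu$ need not be finitely supported or even discrete. The same formula, with the appropriate constants, holds for M\"obius groups of spheres of any dimension. Both results come from an identity valid for Zariski dense random walks on any simple Lie group: the Furstenberg entropy of the flag variety is the smaller of the random walk entropy and the sum of the positive Lyapunov exponents of the adjoint representation.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\mu$ be a probability measure on $SL_2(\R)$ with finite first moment, $\int\log\|g\|\,d\mu(g)<\infty$. Suppose that the group $G_\mu$ generated by $\supp\mu$ is unbounded and totally irreducible, meaning that it leaves no finite subset of the projective line invariant. By a theorem of Furstenberg, the projective line then carries exactly one probability measure $\nu$ with $\nu=\int g\nu\,d\mu(g)$. This paper determines its dimension. We write $\dim\nu=\alpha$, and call $\nu$ exact dimensional, if $\log\nu(B(x,r))/\log r\to\alpha$ as $r\to0$ for $\nu$-a.e.\ $x$.

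Let $g_1,g_2,\dots$ be independent with law $\mu$ and put $W_n=g_1\cdots g_n$. The Lyapunov exponent and the random walk entropy are
\[
\chi(\mu)=\lim_{n\to\infty}\frac1n\E\log\|W_n\|>0,\qquad \hrw(\mu)=\lim_{n\to\infty}\frac1nH(W_n).
\]
Logarithms are to base $2$, and the Shannon entropy $H$ of a law which is not purely atomic is $\infty$. Since $H(\mu)\le H(W_n)\le nH(\mu)$, we have $\hrw(\mu)=\infty$ exactly when $H(\mu)=\infty$. A third invariant is the Furstenberg entropy
\[
h_F(\mu)=\iint\log\frac{dg\nu}{d\nu}\,dg\nu\,d\mu(g).
\]
It is known that $\dim\nu=h_F/2\chi$ \cite{Led83,HS,Lessa}, but $h_F$ is defined in terms of the unknown measure $\nu$. Hochman and Solomyak \cite{HS}, extending the methods of \cite{Hochman}, proved that $\dim\nu=\min\{1,\hrw/2\chi\}$ when $\mu$ has finite support and is Diophantine, that is, when distinct products of length $n$ are at least $c^n$ apart. Rapaport and Ren \cite{RR} proved the analogue for $SL_2(\mathbb C)$, assuming such separation for infinitely many $n$.

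For finitely many contracting similarities of the line, the separation hypothesis was recently removed by OpenAI \cite{OpenAI} and by Kittle and Kogler \cite{KK}, settling the exact overlaps conjecture. Their proofs rest on an entropy inequality for sums of independent random variables. As is pointed out in \cite{KK}, its application depends on the commutativity of addition. We remove the hypothesis for $SL_2(\R)$, and with it the finiteness of the support.

\begin{thm}\label{thm:main}
Let $\mu$ be a probability measure on $SL_2(\R)$ with finite first moment and with $G_\mu$ unbounded and totally irreducible. Then $\nu$ is exact dimensional and
\[
\dim\nu=\min\Bigl\{1,\frac{\hrw(\mu)}{2\chi(\mu)}\Bigr\}.
\]
\end{thm}

\begin{rem}\label{rem:main}
\begin{enumerate}
\item If $\mu$ is discrete and its atoms freely generate a semigroup, then $\hrw(\mu)=H(\mu)$. So for discrete $\mu$, the dimension can be smaller than $\min\{1,H(\mu)/2\chi\}$ only if there is an exact relation among the atoms.
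\item If $\mu$ is not purely atomic, or has infinite entropy, then $\dim\nu=1$. In the totally irreducible case this answers the question on continuous measures of dimension zero raised after \cite[Theorem 1.4]{HS}.
\item Irreducibility cannot be weakened to the requirement that $\chi>0$ and $\nu$ has no atoms. See Example \ref{ex:affine}.
\end{enumerate}
\end{rem}

The proof works in any simple Lie group. Let $G$ be a connected non-compact simple real Lie group with finite centre, $P$ a minimal parabolic subgroup, and $X=G/P$ the flag variety. Call $\mu$ \emph{Zariski dense} if $\Ad G_\mu$ is Zariski dense in $\Ad G$ (over $\R$). In $SL_2(\R)$ this is the same as $G_\mu$ being unbounded and totally irreducible. A Zariski dense $\mu$ has a unique stationary measure $\nu$ on $X$, and $h_F$ and $\hrw$ are defined as before. Finite first moment now means $\int\log\|\Ad g\|\,d\mu<\infty$. Let $\Lambda(\mu)$ be the sum of the positive Lyapunov exponents of $\Ad W_n$, with multiplicity. It equals $2\chi$ for $SL_2(\R)$, and $\sum_{i<j}(\chi_i-\chi_j)$ for $SL_d(\R)$ with exponents $\chi_1>\dots>\chi_d$.

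\begin{thm}\label{thm:entropy}
If $\mu$ is a Zariski dense probability measure on $G$ with finite first moment, then
\[
h_F(\mu)=\min\{\hrw(\mu),\Lambda(\mu)\}.
\]
\end{thm}

When $G_\mu$ is discrete this is the classical identity $h_F=\hrw$ \cite{Led85,Kai00}. For dense subgroups it tells us exactly when $(X,\nu)$ is the Poisson boundary and when $\nu$ has full entropy dimension (Section \ref{sec:appl}). When the action is conformal it gives the dimension.

\begin{thm}\label{thm:sphere}
Let $G$ be the group of orientation preserving M\"obius maps of the sphere $S^q$, $q\ge1$, and let $\mu$ be Zariski dense with finite first moment. Then $\nu$ is exact dimensional and $\dim\nu=q\min\{1,\hrw/\Lambda\}$.
\end{thm}

For $q=1$ this is Theorem \ref{thm:main}. For $q=2$ it is the formula $\dim\nu=\min\{2,\hrw/2\chi\}$ of \cite{RR}, without separation or finite support. We make no claim about absolute continuity. Nor do we compute $\dim\nu$ in higher rank when $\hrw<\Lambda$; for this one would also need a projection theorem, of the kind proved for self-affine measures in \cite{LPZ}.

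The main step is an inequality in which no scale appears. Fix a left-invariant Riemannian metric on $G$ and write $I(\cdot\,;\cdot)$ for mutual information.

\begin{thm}\label{thm:ineq}
Let $\mu$ be as in Theorem \ref{thm:entropy} and suppose that $h_F<\Lambda$. There is a constant $C$ such that, if $h$ is any random element of the closed unit ball of $G$ and $\xi$ is an independent point with law $\nu$, then
\[
H(h)\le C\bigl(1+I(h;h\xi)\bigr).
\]
\end{thm}

Thus the single point $h\xi$ reveals a fixed proportion of the entropy of $h$, up to an additive constant, however tightly the values of $h$ are clustered.

The first half of the proof follows a pattern from the self-similar case. One shows that $\nu$ is not saturated at any scale, deduces that a fair choice between two nearby group elements can be detected at the scale of their distance, and decomposes the law of $h$ into such pairs. These ideas come from Varj\'u \cite{Varju} and Breuillard--Varj\'u \cite{BV}, and our versions are close to the ``uniform nonsaturation'', ``two-point gain'' and ``pair capacity'' of \cite{OpenAI}. The variance energy of \cite{KK} plays a similar role.

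Fair pairs alone do not suffice. The uniform measure on $\{\exp(2^{-10i}Z)\}_{i\le n}$ has entropy $\log n$, but the mass that can be put in fair pairs, summed over all scales, is bounded. In \cite{OpenAI,KK} this loss is overcome by a sumset bound. Our substitute is Proposition \ref{prop:biased}: a choice with odds $1:2^k$ reveals a fixed proportion of its entropy, except at $O(2^{4k})$ scales. The reason is that a small element which is hard to detect would have many conjugates which are also hard to detect, and in a simple group these conjugates are too spread out. A stopping time argument then shows that the exceptional scales carry bounded entropy.

\subsection*{Organization}

Section \ref{sec:geometry} collects metric estimates. Section \ref{sec:furst} recalls the basic theory of random products, computes the entropy of the walk at unit scale, and proves exact dimensionality on spheres. In Section \ref{sec:entropy} we show that $\nu$ has no approximate symmetries when $h_F<\Lambda$, and reduce everything to Theorem \ref{thm:ineq}. That theorem is proved in Section \ref{sec:pairs}. Section \ref{sec:appl} gives applications and examples.

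\subsection*{Notation}

Passing to $\Ad G$ changes entropies by at most the logarithm of the order of the centre, so we assume that $G$ has trivial centre. From now on $\mu$ is Zariski dense with finite first moment. Implied constants depend only on $G$, $\mu$ and choices fixed once and for all.

\medskip
\noindent\begin{tabular}{ll}
\hline
$\g$, $p$, $q$ & The Lie algebra of $G$, $p=\dim G$, $q=\dim X$.\\
$|g|$ & $\log\|\Ad g\|$.\\
$B(x,r)$, $\Omega$ & Closed ball; $\Omega=B(1,1)\subset G$.\\
$W_n$, $\xi$, $\xi_n$ & The walk and its limit points, $\xi=W_n\xi_n$ (Section \ref{sec:classical}).\\
$\D_t$, $\D_t(x)$ & Random dyadic partition, and its cell containing $x$.\\
$\|\sigma\|_r$, $\|\sigma\|_{\D_t}$ & Size of a signed measure at a given scale (Section \ref{sec:scales}).\\
$H(\eta,\mathcal A)$, $H(\eta,\mathcal A|\mathcal B)$ & Entropy and conditional entropy of partitions.\\
$\I(\theta)$, $\I_t(\theta)$, $i_t(\theta)$ & Information revealed by the action (Section \ref{sec:info}).\\
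\hline
\end{tabular}

\section{Geometry of the action}\label{sec:geometry}

This section fixes metrics on $G$ and $X$, and two ways to compare measures on $X$ at a small scale.

\subsection{Metrics}

Let $K$ be a maximal compact subgroup, and give $\g$ the inner product defined by the Killing form and the Cartan involution. Let $d$ be the resulting left-invariant metric on $G$; the choice of metric does not affect Theorem \ref{thm:ineq}. We have $|g|=|g^{-1}|$, $|gg'|\le|g|+|g'|$ and $d(1,g)=O(1+|g|)$. A ball of radius $r$ has Haar measure $\Theta(r^p)$ for $r\le2$, and at most $2^{O(r)}$ for $r\ge1$.

Each tangent space of $X$ is a quotient of $\g$, and we give it the quotient norm. The resulting $K$-invariant metric is also denoted by $d$. The derivative of $g$ on $X$ is induced by $\Ad g$, so
\begin{equation}\label{eq:lip}
d(gx,gy)\le2^{|g|}d(x,y),\qquad|\log\Jac g|\le q|g|,\qquad d(gx,g'x)\le2^{|g|}d(g,g').
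\end{equation}

\begin{lem}\label{lem:doubling}
If $\theta$ is a finitely supported measure on $G$, $x\in G$ and $0<s\le r\le1$, then
\[
\sum_{h\in B(x,r)\cap\supp\theta}\frac{\theta(h)}{\theta(B(h,s))}=O\bigl((r/s)^p\bigr).
\]
\end{lem}

\begin{proof}
Cover $B(x,r)$ by $O((r/s)^p)$ sets of diameter at most $s$. Each contributes at most $1$.
\end{proof}

\subsection{Comparing measures at a given scale}\label{sec:scales}

For a signed measure $\sigma$ on $X$ let
\[
\|\sigma\|_r=\sup\Bigl\{\int f\,d\sigma:\ |f|\le1,\ \Lip f\le1/r\Bigr\}.
\]
This is at most the total variation of $\sigma$, and replacing $r$ by a comparable number changes it by a bounded factor. For Lipschitz $\psi$, for $h,h'\in\Omega$ and for a probability measure $\eta$, the definition and \eqref{eq:lip} give
\begin{equation}\label{eq:norm}
\|g\sigma\|_r\le2^{|g|}\|\sigma\|_r,\quad
\|\psi\sigma\|_r\le(\|\psi\|_\infty+r\Lip\psi)\|\sigma\|_r,\quad
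\|h\eta-h'\eta\|_r=O\Bigl(\frac{d(h,h')}r\Bigr).
\end{equation}

Embed $X$ smoothly in some $\R^N$. Let $U$ be uniform on $[0,1)^N$, and for integers $t\ge0$ let $\D_t$ be the partition of $X$ by the dyadic cubes of side $2^{-t}$, translated by $U$. These partitions are nested, and
\begin{equation}\label{eq:cut}
\PP(\D_t(x)\ne\D_t(y))=O(2^td(x,y)).
\end{equation}
As in \cite{Varju}, we average over the translation: \emph{$U$ is independent of the variables being observed, and every entropy or information involving $\D_t$ is conditioned on $U$.}

Put $\|\sigma\|_{\D_t}=\sum_{Q\in\D_t}|\sigma(Q)|$. If $\sigma$ is a difference of two probability measures, then
\begin{equation}\label{eq:compare}
\|\sigma\|_r\le\|\sigma\|_{\D_t}+O(2^{-t}/r),\qquad\E\|\sigma\|_{\D_t}=O(\|\sigma\|_{2^{-t}}).
\end{equation}
For the first bound, approximate a test function by one that is constant on cells. For the second, use the test function $x\mapsto\E\operatorname{sign}\sigma(\D_t(x))$, which is $O(2^t)$-Lipschitz by \eqref{eq:cut}.

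\section{Furstenberg measure}\label{sec:furst}

We use the standard properties of mutual information: the chain rule, the data processing inequality, Pinsker's inequality, and lower semicontinuity under weak convergence of the joint law. We also use that $I(Y;Y')\le\log R$ whenever the law of $(Y,Y')$ is at most $R$ times a product probability measure.

\subsection{Classical results}\label{sec:classical}

Choose a Borel map $x\mapsto\kappa_x\in K$ with $\kappa_xP=x$. The following theorem combines results of Furstenberg, Guivarc'h--Raugi and Goldsheid--Margulis (see \cite[Chapter 10]{BQ}) with Kaimanovich's form of the Oseledets theorem \cite{Kai89}.

\begin{thm}\label{thm:classical}
The stationary measure $\nu$ on $X$ is unique. There are a vector $\lambda$ in the interior of the positive Weyl chamber, and a function $\xi$ of $(g_1,g_2,\dots)$ with law $\nu$, such that:
\begin{enumerate}
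\item[{\rm(i)}] $\xi=W_n\xi_n$ a.s., where $\xi_n$ is the same function of $(g_{n+1},g_{n+2},\dots)$;
\item[{\rm(ii)}] $d(W_n,\kappa_\xi e^{n\lambda})=o(n)$ a.s.;
\item[{\rm(iii)}] $-\iint\log\Jac g\,d\nu\,d\mu(g)=\Lambda=2\rho(\lambda)\log e$, where $2\rho$ is the sum of the positive restricted roots with multiplicity.
\end{enumerate}
\end{thm}

The variables $\frac1n\sum_{i\le n}|g_i|$ converge in $L^1$. So (ii) also holds in $L^1$, and if we fix an integer $C_1>\E|g_1|$ then
\begin{equation}\label{eq:lln}
\PP(|W_n|>C_1n)=o(1),\qquad\E\bigl(|W_n|\,;\,|W_n|>C_1n\bigr)=o(n).
\end{equation}
By definition $h_F=I(g_1;\xi)$. By (i) and the chain rule,
\begin{equation}\label{eq:nhF}
I(W_n;\xi)=I(g_1,\dots,g_n;\xi)=nh_F.
\end{equation}
In particular $h_F\le\hrw$.

\subsection{The walk at unit scale}

Partition $G$ into the Voronoi cells of a maximal $\frac12$-separated set, and write $\bar g$ for the centre of the cell containing $g$. Thus $d(g,\bar g)\le\frac12$, and the Haar measure of the cells is bounded below. The first claim below is the argument of Kaimanovich's ray criterion \cite{Kai00}.

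\begin{prop}\label{prop:unit}
We have $H(\bar W_n|\xi)=o(n)$ and $H(\bar W_n)=nh_F+o(n)$. Moreover $h_F\le\Lambda$, and
\[
I(W_n;\xi\,|\,\bar W_n)=o(n).
\]
\end{prop}

\begin{proof}
Let $\Xi_n=\kappa_\xi e^{n\lambda}$. A ball of radius $r$ contains at most $2^{O(1+r)}$ centres, so
\begin{equation}\label{eq:ray}
H(\bar W_n|\bar\Xi_n)=O\bigl(1+\E\,d(W_n,\Xi_n)\bigr)=o(n).
\end{equation}
This gives the first claim, and with \eqref{eq:nhF} it gives $H(\bar W_n)\le nh_F+o(n)$. By the formula for Haar measure in the Cartan decomposition, the unit neighbourhood of $Ke^{n\lambda}$ has measure $O(2^{n\Lambda})$. Hence also $H(\bar W_n)\le n\Lambda+o(n)$.

For a lower bound, let $u$ be independent of the walk and Haar distributed on $\Omega$. Given $W_n$, the law of $W_nu$ has bounded density with respect to normalized Haar measure on $B(\bar W_n,2)$. So by the chain rule,
\[
H(\bar W_n)+O(1)\ge I(W_n;W_nu)=\sum_{i=1}^nI(g_i;W_nu\,|\,g_1,\dots,g_{i-1})=\sum_{m=1}^nI(g_1;W_mu).
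\]
Choose $x_m\in X$, as a Borel function of $W_mu$, to minimize $d(W_mu,\kappa_{x}e^{m\lambda})$ up to an error $1$. Then $d(\kappa_{x_m}e^{m\lambda},\kappa_\xi e^{m\lambda})=o(m)$ a.s. Since $G/K$ has non-positive curvature, this forces $\Ad(\kappa_{x_m})\lambda\to\Ad(\kappa_\xi)\lambda$. Since $\lambda$ is regular, $x_m\to\xi$. Lower semicontinuity now gives $\liminf I(g_1;W_mu)\ge h_F$, and so $\liminf H(\bar W_n)/n\ge h_F$.

It follows that $h_F\le\Lambda$ and $H(\bar W_n)=nh_F+o(n)$. Finally,
\[
I(W_n;\xi|\bar W_n)=nh_F-H(\bar W_n)+H(\bar W_n|\xi)=o(n).\qedhere
\]
\end{proof}

\subsection{Exact dimensionality on spheres}

The next statement is not new in substance; see \cite[Theorem 3.4]{HS} and \cite{Lessa,RR,Muk}. We give the usual argument in the generality we need.

\begin{prop}\label{prop:exact}
If $G$ is the M\"obius group of $X=S^q$, then $\nu$ is exact dimensional and $\dim\nu=qh_F/\Lambda$.
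\end{prop}

\begin{proof}
Write $\omega=(g_1,g_2,\dots)$, let $\mathsf S$ be the shift, and set
\[
\varphi_t(\omega)=-\log\nu(B(\xi,2^{-t})),\qquad\psi_t(\omega)=\log\frac{g_1\nu(B(\xi,2^{-t}))}{\nu(B(\xi,2^{-t}))}.
\]
As $h_F<\infty$, we have $g_1\nu\ll\nu$ a.s. Besicovitch's theorem gives $\psi_t\to\psi=\log\frac{dg_1\nu}{d\nu}(\xi)$ a.s., where $\psi\in L^1$ and $\E\psi=h_F$. The Besicovitch maximal inequality, applied with respect to $g_1\nu$ and to $\nu$ respectively, gives for $s>0$
\[
\PP(\inf_t\psi_t<-s)=O(2^{-s}),\qquad\PP(\sup_t\psi_t>s)\le\PP(\psi>s/2)+O(2^{-s/2}).
\]
So $\psi_T^-=\inf_{t\ge T}\psi_t$ and $\psi_T^+=\sup_{t\ge T}\psi_t$ converge to $\psi$ in $L^1$ as $T\to\infty$.

Let $a=-\frac1q\log\Jac g_1(\xi_1)$, so that $\E a=\Lambda/q$. By conformality and \eqref{eq:lip}, there are random variables $a_T^\pm$, with $|a_T^\pm|\le|g_1|$ and $a^\pm_T\to a$, such that for $t\ge T$
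\[
B(\xi_1,2^{a_T^--t})\subseteq g_1^{-1}B(\xi,2^{-t})\subseteq B(\xi_1,2^{a_T^+-t}).
\]
Thus, for $t\ge T$,
\[
\psi_T^-(\omega)+\varphi_{t-a_T^+(\omega)}(\mathsf S\omega)\le\varphi_t(\omega)\le\psi_T^+(\omega)+\varphi_{t-a_T^-(\omega)}(\mathsf S\omega).
\]
Take $T$ large enough that $\E a_T^\pm>0$, and iterate each inequality until the subscript of $\varphi$ first falls below $T$. By the ergodic theorem this takes $n=(1+o(1))t/\E a_T^\pm$ steps. The remainder lies between $0$ and $\varphi_T(\mathsf S^n\omega)$, which is $o(n)$ because $\varphi_T\in L^1$. Hence all limit points of $\varphi_t/t$ lie between $\E\psi_T^-/\E a_T^+$ and $\E\psi_T^+/\E a_T^-$. Let $T\to\infty$.
\end{proof}

\section{Entropy and approximate symmetries}\label{sec:entropy}

We now split $I(h;h\xi)$ into contributions from individual scales. We then show that, if $h_F<\Lambda$, every small element of $G$ moves $\nu$ by a definite amount at its own scale.

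\subsection{Information across scales}\label{sec:info}

Let $\theta$ be a finitely supported positive measure on $G$ of mass $|\theta|$, and let $h$ have law $\theta/|\theta|$ and be independent of $\xi$. Define
\[
\I(\theta)=|\theta|\,I(h;h\xi),\qquad\I_t(\theta)=|\theta|\,I(h;\D_t(h\xi)),\qquad i_t(\theta)=\I_{t+1}(\theta)-\I_t(\theta).
\]
Then $0\le i_t(\theta)\le N|\theta|$ and $\sum_ti_t(\theta)\le\I(\theta)$. If $\eta$ is the law of $h\xi$, then
\[
i_t(\theta)=|\theta|\,H(\eta,\D_{t+1}|\D_t)-\sum_h\theta(h)H(h\nu,\D_{t+1}|\D_t).
\]
Conditional entropy is concave in the measure, so $i_t$ is superadditive. It is also homogeneous and non-negative. Therefore
\begin{equation}\label{eq:super}
\sum_j\theta_j\le C\theta\quad\Longrightarrow\quad\sum_ji_t(\theta_j)\le i_t\Bigl(\sum_j\theta_j\Bigr)\le C\,i_t(\theta).
\end{equation}

\subsection{An entropy deficit at every scale}

\begin{lem}\label{lem:deficit}
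If $h_F<\Lambda$, then for every $C$ there is an $\ell$ with
\[
\limsup_{t\to\infty}H(\nu,\D_{t+\ell}|\D_t)\le q\ell-C.
\]
\end{lem}

\begin{proof}
Let $Q\in\D_t$ and $x\in Q$, and suppose that $|g|\le\ell$. In each cell of $\D_{t+\ell}$ that meets $gQ$, choose a point of $gQ$. The balls of radius $2^{-t-\ell}$ about these points have bounded overlap, and by \eqref{eq:lip} they lie in $gB(x,O(2^{-t}))$. Comparing volumes shows that $gQ$ meets $O(2^{q\ell}\Jac g(x))$ cells of $\D_{t+\ell}$, once $t$ is large in terms of $\ell$. For arbitrary $g$ it meets $O(2^{q(\ell+|g|)})$ cells. So for such $t$ and all $g$,
\[
H(g\nu,\D_{t+\ell})\le H(\nu,\D_t)+q\ell+\int\log\Jac g\,d\nu+2q|g|\,1_{\{|g|>\ell\}}+O(1).
\]
Take $g=W_n$ and $\ell=C_1n$. By stationarity, $\E\int\log\Jac W_n\,d\nu=-n\Lambda$. Using \eqref{eq:lln} and \eqref{eq:nhF}, we get for all large $t$
\[
nh_F\ge H(\nu,\D_{t+\ell})-\E H(W_n\nu,\D_{t+\ell})\ge H(\nu,\D_{t+\ell}|\D_t)-q\ell+n\Lambda-o(n),
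\]
where the error does not depend on $t$. Now choose $n$ large.
\end{proof}

\subsection{Absence of approximate symmetries}

\begin{prop}\label{prop:rough}
If $h_F<\Lambda$, there is a $\delta_0>0$ such that $\|h\nu-\nu\|_r\ge\delta_0$ whenever $0<r=d(1,h)\le\delta_0$.
\end{prop}

\begin{proof}
Suppose not. Passing to a subsequence and using \eqref{eq:norm}, we find $r_j\to0$ such that the set
\[
\mathcal V=\{V\in\g:\ \|\exp(r_jV)\nu-\nu\|_{r_j}\to0\}
\]
contains a unit vector. The distance between $\exp(r(V+V'))$ and $\exp(rV)\exp(rV')$ is $O_{V,V'}(r^2)$, so by \eqref{eq:norm} the set $\mathcal V$ is closed under addition.

Let $V\in\mathcal V$ and $e_j=\exp(r_jV)$. For Lipschitz $\psi$,
\[
e_j(\psi\nu)-\psi\nu=(\psi\circ e_j^{-1}-\psi)\,e_j\nu+\psi\,(e_j\nu-\nu),
\]
and both terms tend to $0$ in $\|\cdot\|_{r_j}$. For $\mu$-a.e.\ $g$ we have $g\nu\ll\nu$, so $g\nu$ is a limit in total variation of measures $\psi\nu$. Hence $\|e_jg\nu-g\nu\|_{r_j}\to0$. Applying $g^{-1}$ shows that $\Ad(g^{-1})V\in\mathcal V$. The span of $\mathcal V$ is therefore $G_\mu$-invariant, and by Zariski density and simplicity it is all of $\g$.

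Fix a basis $V_1,\dots,V_p\in\mathcal V$. Given $\ell$, let $V=\sum a_iV_i$, with the $a_i$ independent and uniform on $\{0,\dots,2^\ell-1\}$. Put
\[
\nu_j=\E\,\exp(r_jV)\nu,\qquad t_j=\lceil-\log r_j\rceil-\ell.
\]
Then $\|\nu_j-\nu\|_{r_j}\to0$, and so $\E\|\nu_j-\nu\|_{\D_{t_j+\ell}}\to0$ by \eqref{eq:compare}. Each cell of $\D_{t_j}$ has at most $2^{N\ell}$ subcells in $\D_{t_j+\ell}$. By the continuity of conditional entropy,
\[
H(\nu_j,\D_{t_j+\ell}|\D_{t_j})-H(\nu,\D_{t_j+\ell}|\D_{t_j})\to0.
\]

For $x\in X$ we have $\exp(r_jV)x=x+r_j\sum a_iV_i(x)+O_\ell(r_j^2)$ in $\R^N$, where $V_i(x)$ is the value at $x$ of the vector field defined by $V_i$. Some $q$ of the vectors $V_i(x)$ form a basis of $T_xX$, with bounds uniform in $x$. So for large $j$, the law of $\exp(r_jV)x$ is supported on a set of diameter $O(2^{-t_j})$ and gives mass $O(2^{-q\ell})$ to each cell of $\D_{t_j+\ell}$. These constants do not depend on $\ell$ or $x$. Averaging over $x$, concavity gives $H(\nu_j,\D_{t_j+\ell}|\D_{t_j})\ge q\ell-O(1)$. Since $\ell$ is arbitrary, this contradicts Lemma \ref{lem:deficit}.
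\end{proof}

\subsection{Reduction of the main theorems to Theorem \ref{thm:ineq}}

We have seen that $h_F\le\min\{\hrw,\Lambda\}$. Suppose that $h_F<\Lambda$. Given $\bar W_n$, the element $h=\bar W_n^{-1}W_n$ lies in $\Omega$ and is independent of $\xi_n$, and $\bar W_n^{-1}\xi=h\xi_n$. Apply Theorem \ref{thm:ineq} to each conditional law and average. By Proposition \ref{prop:unit},
\[
H(W_n)=H(\bar W_n)+H(W_n|\bar W_n)\le H(\bar W_n)+C\bigl(1+I(W_n;\xi|\bar W_n)\bigr)=nh_F+o(n).
\]
So $\hrw=h_F$, which proves Theorem \ref{thm:entropy}. Theorems \ref{thm:sphere} and \ref{thm:main} follow by Proposition \ref{prop:exact}.

\section{Pairs, conjugation, and completion of the proof}\label{sec:pairs}

Throughout this section $h_F<\Lambda$. A \emph{pair of depth $L$} is a pair $h,h'\in\Omega$ with $2^{-L-1}<d(h,h')\le2^{-L}$.

\subsection{Fair pairs}

We first note that a pair is almost invisible at scales much coarser than its depth. For $R\ge1$ and $0\le m\le L$,
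\begin{equation}\label{eq:coarse}
\I_{L-m}(\delta_h+R\delta_{h'})=O(2^{-m}\log2R).
\end{equation}
Indeed, revealing $\xi$ as well can only increase the information. Given $\xi$, nothing is learned unless $h\xi$ and $h'\xi$ lie in different cells, and by \eqref{eq:cut} this has probability $O(2^{-m})$. The entropy of the choice between $h$ and $h'$ is $O(R^{-1}\log2R)$, and the total mass is $1+R$.

\begin{lem}\label{lem:fair}
There are integers $L_0\ge m_0\ge1$ and a $c>0$ such that every pair of depth $L\ge L_0$ satisfies
\[
\sum_{t=L-m_0}^{L+m_0-1}i_t(\delta_h+\delta_{h'})\ge c.
\]
\end{lem}

\begin{proof}
Apply Proposition \ref{prop:rough} to $h'^{-1}h$. By \eqref{eq:norm} and \eqref{eq:compare}, for large $L$ we get $\|h\nu-h'\nu\|_{\D_{L+m}}\ge c'-O(2^{-m})$ with $c'>0$. By Pinsker's inequality, $\I_{L+m}(\delta_h+\delta_{h'})$ is bounded below by a positive constant for all large $m$. Subtract \eqref{eq:coarse} and take $m$ large.
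\end{proof}

For a finitely supported probability measure $\theta$ on $\Omega$ and $h\in\supp\theta$, write
\[
M_L(h)=\theta(B(h,2^{-L})),\qquad\mathcal A_L(h)=B(h,2^{-L})\setminus B(h,2^{-L-1}),
\]
\[
w_L(h)=\frac{\theta(\mathcal A_L(h))}{M_L(h)}=1-\frac{M_{L+1}(h)}{M_L(h)}.
\]

\begin{cor}\label{cor:fair}
For every $T\ge L_0$ we have $\sum_{L=L_0}^T\int w_L\,d\theta=O(\I_{T+m_0}(\theta))$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:doubling},
\[
\sum_h\sum_{h'\in\mathcal A_L(h)}\frac{\theta(h)\theta(h')}{M_L(h)}(\delta_h+\delta_{h'})\le O(1)\,\theta.
\]
The coefficients add up to $\int w_L\,d\theta$. So \eqref{eq:super} and Lemma \ref{lem:fair} give $\int w_L\,d\theta=O\bigl(\sum_{t=L-m_0}^{L+m_0-1}i_t(\theta)\bigr)$. Sum over $L$.
\end{proof}

This controls entropy when the entropy is comparable to the number of scales involved.

\begin{cor}\label{cor:dense}
Let $L_0\le S<T$. If all distances between distinct atoms of $\theta$ lie in $(2^{-T},2^{-S}]$, then
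\[
H(\theta)^2=O\bigl((T-S)(1+\I_T(\theta))\bigr).
\]
\end{cor}

\begin{proof}
Here $M_S=1$ and $M_T(h)=\theta(h)$, so $H(\theta)=\sum_{L=S}^{T-1}\int-\log(1-w_L)\,d\theta$. We have $-\ln(1-w)\le\sqrt{w/(1-w)}$, and by Lemma \ref{lem:doubling},
\[
\int\frac{d\theta}{1-w_L}=\sum_x\theta(x)\sum_{h\in B(x,2^{-L})}\frac{\theta(h)}{M_{L+1}(h)}=O(1).
\]
Now apply Cauchy--Schwarz, Corollary \ref{cor:fair}, and the bound $\I_{T+m_0}(\theta)\le\I_T(\theta)+Nm_0$.
\end{proof}

\subsection{Spreading by conjugation}

Let $G$ act on the projective space $\mathbf P(\g)$ through $\Ad$. In the angle metric, $g$ is $2^{2|g|}$-Lipschitz. Let $\mathcal P_s$ be a partition of $\mathbf P(\g)$ into sets of diameter at most $2^{-s}$, such that each ball of radius $2^{-s}$ meets $O(1)$ of them. Put $C_2=4C_1+1$.

\begin{lem}\label{lem:spread}
There is a $c_1>0$ such that for all large $j$ and all $v_0\in\mathbf P(\g)$, the cell of $\mathcal P_{C_2j}$ containing $W_j^{-1}v_0$ has entropy at least $c_1j$.
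\end{lem}

\begin{proof}
Let $f_1,f_2,\dots$ be independent with the law of $g_1^{-1}$, and let $\Sigma$ be the support of this law. Then $W_j^{-1}$ is distributed as $f_1\cdots f_j$.

Let $\mathcal T_n$ be the set of probability measures $\tau$ on $\mathbf P(\g)$ such that $s\tau$ is the same for all $s\in\Sigma^n$. We claim that some $\mathcal T_{n_0}$ is empty. These sets are compact and decreasing, so otherwise some $\tau$ is fixed by the group $\Gamma$ generated by $\bigcup_n(\Sigma^n)^{-1}\Sigma^n$. We have $s^{-1}\Gamma s\subseteq\Gamma$ for $s\in\Sigma$, so the Zariski closure of $\Gamma$ is normalized by $\Sigma$, and hence by $G$. As $\Sigma$ has more than one point, $\Gamma$ is non-trivial, and by simplicity it is Zariski dense. It is then unbounded and acts strongly irreducibly on $\g$. By Furstenberg's lemma \cite{Fur}, such a group fixes no probability measure on $\mathbf P(\g)$. This proves the claim.

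Next, there is an $\eps_0>0$ with the following property. If $f$ is distributed as $f_1\cdots f_{n_0}$, if $v$ is a random point independent of $f$, and if $v'$ is a random point with $d(v',fv)\le\eps_0$, then $I(f;v')\ge\eps_0$. Otherwise, taking a weak limit of the laws of $(f,v,v')$, we would get $v$ independent of $f$ with $I(f;fv)=0$. The law of $v$ would then belong to $\mathcal T_{n_0}$.

Let $Y$ be the cell containing $f_1\cdots f_jv_0$. Group the factors into $\lfloor j/n_0\rfloor$ blocks of length $n_0$ and a remainder. By the chain rule, $H(Y)$ is at least the sum over the blocks of
\[
I(\text{block}\,;Y\,|\,\text{earlier blocks}).
\]
Let $f$ be the product of a given block, $F$ the product of the earlier blocks, and $v$ the image of $v_0$ under the later factors. By Markov's inequality, $|F|\le2C_1j$ with probability at least $\frac12$. In that case $F$ and $Y$ determine $fv$ up to an error $2^{4C_1j-C_2j}=2^{-j}$, which is at most $\eps_0$ for large $j$. So each term of the sum is at least $\eps_0/2$.
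\end{proof}

\subsection{Biased pairs}

\begin{prop}\label{prop:biased}
There are integers $m_1,k_0\ge1$, a $c>0$, and for each $k\ge k_0$ a set $E_k$ of $O(2^{4k})$ non-negative integers containing $\{0,\dots,m_1\}$, such that every pair of depth $L\ge0$ with $L\notin E_k$ satisfies
\[
\sum_{t=L-m_1}^{L+k-1}i_t(\delta_h+2^k\delta_{h'})\ge ck.
\]
\end{prop}

\begin{proof}
Put $C_3=C_1+C_2$ and $j=\lfloor k/(C_1+C_3)\rfloor$. Let $E_k$ consist of all $L<2k$, together with those $L\ge2k$ for which
\[
I\bigl(W_j;\D_{L+k}(\xi)\,\big|\,\D_{L-k}(\xi)\bigr)>2^{-3k}.
\]
By the chain rule and \eqref{eq:nhF}, the sum of the left side over $L$ is at most $2kjh_F$. So $|E_k|=O(2^{4k})$.

Fix a pair of depth $L\notin E_k$, and put $T=L+k$ and $\gamma=h'^{-1}h$. It suffices to find $\delta>0$ such that, for large $k$,
\begin{equation}\label{eq:goal}
\I_T(\delta_h+2^k\delta_{h'})\ge\delta k.
\end{equation}
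For then we can subtract \eqref{eq:coarse}, choosing $m_1$ large in terms of $\delta$ and $k_0>m_1$. Let $\eps,\beta\in(0,\frac14)$ be constants to be fixed at the end, let $\delta=\beta\eps/2$, and suppose that \eqref{eq:goal} fails. Below, ``large $k$'' is uniform in $L$ and in the pair.

\medskip
\emph{Step 1: $\gamma\nu$ is nearly dominated by $\nu$.} Let $\eta=(h\nu+2^kh'\nu)/(1+2^k)$. The left side of \eqref{eq:goal} is at least the average over $U$ of
\[
\sum_{Q\in\D_T}h\nu(Q)\log\frac{h\nu(Q)}{\eta(Q)}.
\]
Fix a translation for which this sum is at most $\delta k$. The negative terms add up to at least $-1$. So for large $k$, the cells with $h\nu(Q)>2^{\beta k}\eta(Q)$ have total $h\nu$-mass at most $(\delta k+1)/\beta k\le\eps$. Call the other cells good. They satisfy
\[
h\nu(Q)\le R\,h'\nu(Q),\qquad R=2^{\beta k+1}\le2^k.
\]
Let $x$ have law $\nu$, and let $\Ev_1$ be the event that $hx$ lies in a good cell $Q$. On $\Ev_1$, sample $y$ so that $h'y$ has law $h'\nu$ conditioned on $Q$. Off $\Ev_1$, put $y=x$. Then $\PP(\Ev_1)\ge1-\eps$ and $d(x,y)=O(2^{-L})$, and
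\begin{equation}\label{eq:dom}
d(\gamma x,y)=O(2^{-T})\ \text{ on }\Ev_1,\qquad\PP(\Ev_1,\ y\in\cdot\,)\le R\nu.
\end{equation}

\emph{Step 2: the same is true of typical conjugates of $\gamma$.} Now define the partitions by a fresh translation $U$, independent of $(x,y)$. For a cell $Q$, let $\pi_Q$ be the law of $W_j$ given $\xi\in Q$. Since $L\notin E_k$, Pinsker's inequality gives, in total variation,
\[
\E\int\|\pi_{\D_T(z)}-\pi_{\D_{L-k}(z)}\|\,d\nu(z)=O(2^{-3k/2}).
\]
By \eqref{eq:cut}, $\D_{L-k}(x)=\D_{L-k}(y)$ with probability $1-O(2^{-k})$. Together with \eqref{eq:dom}, this gives
\begin{equation}\label{eq:post}
\E\bigl(\|\pi_{\D_T(x)}-\pi_{\D_T(y)}\|\,;\,\Ev_1\bigr)=O(2^{-k}+R\,2^{-3k/2})=O(2^{-k/2}).
\end{equation}

Given $x,y$ and $U$, sample $(g,x')$ from the law of $(W_j,\xi_j)$ conditioned on $\xi\in\D_T(x)$. Sample $(\tilde g,y')$ from the law of $(W_j,\xi_j)$ conditioned on $\xi\in\D_T(y)$. Couple these so that $g=\tilde g$ with the largest possible probability. Writing $\mu_j$ for the law of $W_j$, we see that $(g,x')$ has law $\mu_j\times\nu$, and by \eqref{eq:dom} that $\PP(\Ev_1,\ (\tilde g,y')\in\cdot\,)\le R\,\mu_j\times\nu$. Let
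\[
\Ev=\Ev_1\cap\{g=\tilde g\}\cap\{|g|\le C_1j\}.
\]
By \eqref{eq:post} and \eqref{eq:lln}, $\PP(\Ev)\ge1-2\eps$ for large $k$.

On $\Ev$ we have $gx'\in\D_T(x)$ and $gy'\in\D_T(y)$, so $d(\gamma gx',gy')=O(2^{-T})$. Put $T'=L+C_3j$, so that $T'\le T-C_1j$. Applying $g^{-1}$, we obtain
\begin{equation}\label{eq:conj}
d(g^{-1}\gamma g\,x',y')=O(2^{-T'})\ \text{ on }\Ev,\qquad\PP(\Ev,\ (g,y')\in\cdot\,)\le R\,\mu_j\times\nu.
\end{equation}

\emph{Step 3: the conjugates can be told apart.} Write $\gamma=\exp Z$ with $\|Z\|=\Theta(2^{-L})$. If $|g|\le C_1j$, then $g^{-1}\gamma g=\exp(\Ad(g^{-1})Z)$, where
\[
2^{-C_1j}\|Z\|\le\|\Ad(g^{-1})Z\|\le2^{C_1j}\|Z\|.
\]
Let $S=L-(C_1+1)j$. For large $k$ we have $S\ge k\ge L_0$, and these conjugates lie in $B(1,2^{-S-1})$. Let $\mathcal B$ be a maximal subset of this ball whose points are more than $2^{-T'}$ apart. Then $\log|\mathcal B|\le C_4j$ for a constant $C_4$. Let $b=b(g)$ be a point of $\mathcal B$ nearest to $g^{-1}\gamma g$ if $|g|\le C_1j$, and a fixed point of $\mathcal B$ otherwise. Let $\theta$ be the law of $b$.

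When $|g|\le C_1j$, the point $b$ determines the direction of $\Ad(g^{-1})Z$ up to an error $O(2^{-(C_3-C_1)j})=O(2^{-C_2j})$. It therefore determines its cell in $\mathcal P_{C_2j}$ up to $O(1)$ choices. The complementary event has probability $o(1)$, and there are $2^{O(j)}$ cells. So Lemma \ref{lem:spread} gives $H(\theta)\ge c_1j-o(j)$. Since $T'-S=O(j)$, Corollary \ref{cor:dense} shows that for large $k$
\begin{equation}\label{eq:lower}
\I_{T'}(\theta)\ge c_2j,
\end{equation}
where $c_2>0$ does not depend on $\eps$ or $\beta$.

\medskip
\emph{Step 4: contradiction.} Take one more fresh translation, and let $Y=\D_{T'}(bx')$. Since $b$ and $x'$ are independent, $\I_{T'}(\theta)=I(b;Y)$. Revealing whether $\Ev$ occurs, we get
\[
I(b;Y)\le1+I(b;Y|\Ev)+2\eps\log|\mathcal B|.
\]
On $\Ev$ we have $d(bx',y')=O(2^{-T'})$ by \eqref{eq:conj}, so $y'$ determines $Y$ up to $O(1)$ choices. Also by \eqref{eq:conj}, the law of $(b,y')$ given $\Ev$ is at most $2R\,\theta\times\nu$. Hence
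\[
I(b;Y|\Ev)\le I(b;y'|\Ev)+O(1)\le\log R+O(1).
\]
Comparing with \eqref{eq:lower} gives $c_2j\le\beta k+2\eps C_4j+O(1)$. If $\eps<c_2/8C_4$ and $\beta<c_2/4(C_1+C_3)$, this is false for large $k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ineq}}

It is enough to treat finitely supported laws. Indeed, let $\theta_n$ be the empirical measure of $n$ independent samples from the law of $h$. A point chosen according to $\theta_n$ has the law of $h$, and its image of $\xi$ depends on the samples only through that point. Hence $\E\,\I(\theta_n)\le I(h;h\xi)$. Also $\liminf\E H(\theta_n)\ge H(h)$, because $H$ is the supremum of the entropies of finite Borel partitions.

So let $\theta$ be a finitely supported probability measure on $\Omega$, and put $a_L(h)=-\log M_L(h)$. This is non-decreasing in $L$ and equals $-\log\theta(h)$ for large $L$. By Lemma \ref{lem:doubling} and Jensen's inequality, $\int a_{L_0}\,d\theta=O(1)$.

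\medskip
\emph{Jumps.} Let $A=p+5$. Call $L\ge L_0$ a \emph{jump} of $h$ if $a_{L+1}(h)-a_L(h)>Ak_0$. At a jump we have $w_L(h)\ge\frac12$. At any other $L\ge L_0$,
\[
a_{L+1}(h)-a_L(h)=-\log(1-w_L(h))=O(w_L(h)).
\]
We cover the jumps of $h$ by disjoint intervals $[L_i,L_i+k_i)$, $i\ge1$. Let $L_1$ be the first jump, if there is one. Given $L_i$, let $k_i$ be the least integer $k\ge1$ with
\[
a_{L_i+k}(h)-a_{L_i}(h)\le Ak,
\]
and let $L_{i+1}$ be the first jump that is at least $L_i+k_i$. The process stops after finitely many steps. Since $L_i$ is a jump, $k_i>k_0$. By construction,
\[
-\log\theta(h)\le a_{L_0}(h)+O\Bigl(\sum_{L\ge L_0}w_L(h)\Bigr)+A\sum_ik_i.
\]
Let $F_{L,k}$ be the set of $h$ for which $(L,k)$ is one of the pairs $(L_i,k_i)$. Integrating, and using Corollary \ref{cor:fair}, we get
\begin{equation}\label{eq:jumps}
H(\theta)\le O(1+\I(\theta))+A\sum_{L,k}k\,\theta(F_{L,k}).
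\end{equation}

\emph{Long jumps are rare.} If $h\in F_{L,k}$, then the minimality of $k$ gives $M_{L+k-1}(h)<2^{-A(k-1)}M_L(h)$. By Lemma \ref{lem:doubling}, for every $x\in G$,
\begin{equation}\label{eq:load}
\sum_{h\in F_{L,k}\cap B(x,2^{-L})}\frac{\theta(h)}{M_L(h)}=O\bigl(2^{-A(k-1)}2^{p(k-1)}\bigr)=O(2^{-5k}).
\end{equation}
Integrating over $x$ with respect to $\theta$ gives $\theta(F_{L,k})=O(2^{-5k})$. The terms of \eqref{eq:jumps} with $L\in E_k$ therefore add up to $O(\sum_kk\,2^{4k}2^{-5k})=O(1)$.

\medskip
\emph{The other jumps are detected.} For $L\notin E_k$ let
\[
\theta_{L,k}=\sum_{h\in F_{L,k}}\ \sum_{h'\in\mathcal A_L(h)}\frac{\theta(h)\theta(h')}{M_L(h)}\,(\delta_h+2^k\delta_{h'}).
\]
The coefficients add up to $\int_{F_{L,k}}w_L\,d\theta\ge\frac12\theta(F_{L,k})$. By Proposition \ref{prop:biased} and \eqref{eq:super},
\begin{equation}\label{eq:paid}
\sum_{t=L-m_1}^{L+k-1}i_t(\theta_{L,k})\ge\frac c2\,k\,\theta(F_{L,k}).
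\end{equation}
On the other hand, \eqref{eq:load} with $x=h'$ shows that
\[
\theta_{L,k}\le\theta|_{F_{L,k}}+O(2^{-4k})\,\theta.
\]
Fix $t$, and sum this over the pairs $(L,k)$ with $L\notin E_k$ and $L-m_1\le t<L+k$. A given $h$ belongs to at most $m_1+1$ of the sets $F_{L,k}$ involved, since its intervals $[L_i,L_i+k_i)$ are disjoint and the relevant ones meet $[t,t+m_1]$. For each $k$ there are at most $k+m_1$ values of $L$. So the sum of the $\theta_{L,k}$ is at most $O(1)\,\theta$, and by \eqref{eq:super} the sum of the $i_t(\theta_{L,k})$ is $O(i_t(\theta))$. Summing over $t$ and using \eqref{eq:paid},
\[
\sum_k\sum_{L\notin E_k}k\,\theta(F_{L,k})=O\Bigl(\sum_ti_t(\theta)\Bigr)=O(\I(\theta)).
\]
With \eqref{eq:jumps}, this proves that $H(\theta)=O(1+\I(\theta))$. \qed

\section{Applications and examples}\label{sec:appl}

\subsection{Poisson boundaries and full dimension}

\begin{cor}
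Let $\mu$ be as in Theorem \ref{thm:entropy}, with $H(\mu)<\infty$, and regard it as a measure on the countable group generated by its atoms. Then $(X,\nu)$ is its Poisson boundary if and only if $\hrw\le\Lambda$.
\end{cor}

\begin{proof}
The space $(X,\nu)$ is a $\mu$-boundary. When $H(\mu)<\infty$, a $\mu$-boundary is the Poisson boundary exactly when its Furstenberg entropy equals $\hrw$ \cite{KV,Kai00}. Apply Theorem \ref{thm:entropy}.
\end{proof}

\begin{cor}
Let $\mu$ be as in Theorem \ref{thm:entropy}. Then $\frac1tH(\nu,\D_t)\to\dim X$ if and only if $\hrw\ge\Lambda$.
\end{cor}

\begin{proof}
If $\hrw<\Lambda$, then Lemma \ref{lem:deficit} gives $\limsup\frac1tH(\nu,\D_t)<q$.

Otherwise $h_F=\Lambda$, and $H(\bar\Xi_n)\ge n\Lambda-o(n)$ by \eqref{eq:ray} and Proposition \ref{prop:unit}. Suppose that $\kappa,\kappa'\in K$ and $d(\kappa e^{n\lambda},\kappa'e^{n\lambda})\le2$. Then $\kappa^{-1}\kappa'=e^{n\lambda}ue^{-n\lambda}$ with $u$ bounded. This element preserves, up to an exponentially small error, the flag in $\g$ formed by the sums of the top eigenspaces of $\operatorname{ad}\lambda$. The stabilizer of that flag is $P$, so $d(\kappa P,\kappa'P)=O(2^{-cn})$ for some $c>0$.

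Let $t=\lfloor cn\rfloor$ and $Q\in\D_t$. By the previous paragraph, the unit neighbourhood of $\{\kappa e^{n\lambda}:\kappa P\in Q\}$ has $\Theta(2^{qt})$ disjoint left translates by elements of $K$. They all lie in the unit neighbourhood of $Ke^{n\lambda}$, which has measure $O(2^{n\Lambda})$. So given $\D_t(\xi)$, there are $O(2^{n\Lambda-qt})$ possible values of $\bar\Xi_n$. Hence $H(\nu,\D_t)\ge qt-o(t)$.
\end{proof}

\subsection{Measures near the identity in $SL_2(\R)$}

We can now drop the Diophantine hypothesis from \cite[Theorem 1.3]{HS}.

\begin{cor}
For each $\delta>0$ there is a neighbourhood of the identity in $SL_2(\R)$ with the following property. If $\mu$ is a purely atomic measure supported in it, each atom has mass at least $\delta$, and $G_\mu$ is unbounded and totally irreducible, then $\dim\nu=1$.
\end{cor}

\begin{proof}
It is shown in \cite[Section 6.3]{HS}, using Breuillard's strong Tits alternative and no separation, that such measures satisfy $\hrw\ge c(\delta)>0$. If the neighbourhood is small enough, then $2\chi\le c(\delta)$. Apply Theorem \ref{thm:main}.
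\end{proof}

\begin{example}
Let $\mu$ give mass $\frac12$ to each of
$\left(\begin{smallmatrix}1&0\\s&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$.
These matrices generate a free semigroup when $s=2$, and hence also when $s$ is transcendental. Since $\chi\le\log(1+|s|)$, we get $\dim\nu=1$ for \emph{every} transcendental $s$ with $|s|\le\sqrt2-1$. Certain algebraic $s$ were treated in \cite[Section 6.2]{HS}.
\end{example}

\subsection{The role of irreducibility}

\begin{example}\label{ex:affine}
Let $J$ take values in $\mathbb N\cup\{\infty\}$, with $\PP(J<\infty)=\eps$ and $H(J)=\infty$. Let $\mu$ be the law of the map $x\mapsto x/3+3^{-J}$, viewed as an element of $SL_2(\R)$. It has compact support, $\chi>0$ and $\hrw=\infty$. Its stationary measure $\nu$ on $\R$ has no atoms, and is the law of
\[
\sum_{n\ge0}3^{-n-J_n}=\sum_tN_t3^{-t},\qquad N_t=\#\{n:n+J_n=t\},
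\]
where the $J_n$ are independent copies of $J$. Since $\E N_t\le\eps$, we have $H(N_t)=O(\eps\log(1/\eps))$ for small $\eps$. The terms with $t>T$ have a sum of mean $O(3^{-T})$, so they add only $O(1)$ to the entropy at scale $3^{-T}$. Thus the upper entropy dimension of $\nu$ is $O(\eps\log(1/\eps))$, and for small $\eps$ the formula of Theorem \ref{thm:main} fails. In this example conjugation preserves the direction of the translations in $\g$, so there is no analogue of Lemma \ref{lem:spread}.
\end{example}

\end{document}
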